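\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Non-commutative multiplicative chaos on the circle:\\ phase transition and exact law}
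\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the isotropic matrix-valued chaos attached to the unitarising measures of a loop group. In every irreducible representation, we prove convergence in the whole subcritical phase, locate the phase transition and construct the critical measure. On a highest weight vector, the limit is exactly a scalar Gaussian multiplicative chaos times an independent product of powers of Gamma variables. This yields a non-commutative Fyodorov--Bouchaud formula and the sharp range and scaling of the moments.
\end{abstract}

\section{Introduction}

Kahane's multiplicative chaos \cite{Kah} gives a meaning to the exponential of a logarithmically correlated Gaussian field. The scalar theory is now well understood \cite{RV}. For a covariance $\gamma^2\ln\frac1{|x-y|}$ in dimension $d$, the limit measure is non-trivial exactly when $\gamma^2<2d$, and a critical measure appears at $\gamma^2=2d$ after a further normalization \cite{DRSV,JS}. On the circle, the law of the total mass is given by the Fyodorov--Bouchaud formula \cite{FB,Rem,CN}.

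A matrix version was called for by models of vorticity stretching in turbulence \cite{CRoV,PGC}. Chevillard, Rhodes and Vargas \cite{CRV} constructed the exponential of an isotropic Gaussian field of symmetric matrices in the $L^2$ phase $\gamma^2<d$. They asked for the phase transition, and they conjectured that non-commutativity adds a logarithmic factor to the scaling of the moments. In their model the contributions of the different scales are first added and then exponentiated. In a non-commutative cascade they are multiplied in order, and the logarithm of the density is no longer Gaussian.

On the circle there is a canonical object of this second kind, which comes from the unitarising measures of loop groups studied by Pickrell \cite{Pic1,Pic2} and Baverez \cite{Bav1}. Such a measure produces a random holomorphic matrix function $f$ on the disc, and the chaos is the renormalized boundary value of $f^*f$. It was introduced by Baverez \cite{Bav2}, whose construction uses second moments and is limited to the $L^2$ phase. He left open the rest of the subcritical phase and the multifractal spectrum.

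In this paper we determine the phase transition of this chaos, its critical version, and the exact law of its quadratic form on a highest weight vector. We do not use its moments, which can all be infinite from order one on. Instead we factor a highest weight column of $f$ into an ordered product of independent matrices and an independent scalar. We show that the scalar is exactly lognormal, and that the ordered product averages out at the boundary, leaving one random constant.

Several ideas come from earlier work. The coordinates that we use are the root subgroup coordinates of Pickrell and Pittman-Polletta \cite{PP}, which go back to Lu \cite{Lu} in finite dimension. Their independence, with a Gaussian Cartan part, was conjectured by Pickrell \cite{Pic2}; we prove the portion of this statement that we need. A Gaussian Cartan field with a shifted coupling is also familiar from the $H^3$ Wess--Zumino--Witten model \cite{Gaw,GKR}.

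Section 2 describes the model and states the results, which are proved in Section 3. The appendix constructs the unitarising measures of $SU(N)$ and collects the known facts that we use.

\medskip
\noindent Notations: $\D$ is the unit disc and $\T$ the unit circle. For a Laurent series $A$, we write $A_n$ for its coefficients, $\Res A=A_{-1}$, and $A_{>0}$, $A_{\le0}$ for the corresponding partial sums. Hermitian products $\langle\cdot,\cdot\rangle$ are linear in the second variable. The letter $C$ denotes constants which may change from line to line.

\section{Framework and main results}

Let $G$ be a compact, simply connected, simple Lie group; the main example is $SU(N)$. We realize $G$ inside some $SU(N)$ so that, in the decomposition $\fg_\C=\fn_-\oplus\fh\oplus\fn_+$, the three summands consist of strictly lower triangular, diagonal and strictly upper triangular matrices. The invariant bilinear form $(\cdot,\cdot)$ is normalized so that long roots have squared length $2$, and it identifies $\fh$ with its dual. We write $\alpha^\vee=2\alpha/|\alpha|^2$, $\rho$ for half the sum of the positive roots, $\vartheta$ for the highest root and $h^\vee$ for the dual Coxeter number. Thus
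\begin{equation}\label{coxeter}
(\rho,\vartheta)=h^\vee-1,\qquad \sum_{\alpha>0}(\alpha,X)(\alpha,X')=h^\vee(X,X')\quad (X,X'\in\fh).
\end{equation}

Scalar chaos on $\T$ is the boundary value of $|e^{\varphi}|^2$ for a Gaussian holomorphic function $\varphi$, whose law is characterized by integration by parts. The following definition is the non-commutative version of that characterization.

Let $\cP$ be the set of holomorphic maps $f:\D\to G_\C$ with $f(0)=1$, and let $L^-=G_\C[z^{-1}]$. A Laurent polynomial loop $u$ acts on a generic $f\in\cP$ by letting $u\cdot f$ be the element of $\cP$ which lies in $ufL^-$. For a Laurent polynomial $\xi$ with values in $\fg_\C$, we set
\[
D_\xi f=f\,(f^{-1}\xi f)_{>0},\qquad c_\xi(f)=\Res\,(\xi,f'f^{-1}).
\]
The vector field $D_\xi$ is the derivative of the above action. Let $L\fg$ be the set of those $\xi$ which are anti-Hermitian on $\T$.

Let $\mathcal H_r$ be the Hilbert space of matrix power series with $\|f\|_r^2=\sum_n(1+n)^2r^{2n}|f_n|^2<\infty$. It is stable under products. A \emph{test function} is a real function $\Phi$ on $\cP$ which, for some $r<1$, extends smoothly to a neighbourhood of $\cP$ in $\mathcal H_r$, vanishes on $\cP$ outside a ball, and has all its derivatives bounded on bounded subsets of $\cP$.

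We say that a random $f\in\cP$ follows a \emph{unitarising measure of level $k$} if
\begin{equation}\label{ward}
\E\big[D_\xi\Phi+2k\,\Re(c_\xi)\,\Phi\big]=0\qquad\text{for all }\xi\in L\fg\text{ and all test functions }\Phi.
\end{equation}
This is the infinitesimal form of the covariance of the formal measure ``Haar measure on the loop group times a power of the Toeplitz determinant'' \cite{Pic1,Pic2,Bav1}. For constant $\xi$, it says that the law of $f$ is invariant under conjugation by $G$.

\begin{proposition}\label{exist}
For $G=SU(N)$, a unitarising measure exists at every level $k>-1$.
\end{proposition}

We prove this in the appendix, so that the matrix case is self-contained. For other groups, existence is the subject of \cite{Pic1,Bav1} and we do not reprove it. Our results hold for every $G$ and every measure satisfying \eqref{ward}.

From now on we fix $k>-1$ and such an $f$. Let $(V,\varrho)$ be an irreducible unitary representation of $G$, extended holomorphically to $G_\C$, with highest weight $\lambda\ne0$ and unit highest weight vector $v$. Put
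\[
b=k+h^\vee,\qquad \gamma^2=\frac{2|\lambda|^2}{b},\qquad \Delta=\frac{(\lambda,\lambda+2\rho)}{b}.
\]
We study, as $r\to1$, the matrix-valued measures
\begin{equation}\label{defM}
M^r(d\theta)=(1-r^2)^{\Delta}\,\varrho\big(f(re^{i\theta})\big)^*\varrho\big(f(re^{i\theta})\big)\,\frac{d\theta}{2\pi}.
\end{equation}
For $\gamma^2\le2$, we denote by $\cM_\gamma$ the scalar Gaussian multiplicative chaos on $\T$ with covariance $\gamma^2\ln\frac1{|e^{i\theta}-e^{i\theta'}|}$, normalized as in Lemma \ref{scalar}.

\begin{theorem}\label{main}
The following limits hold weakly in probability as $r\to1$.
\begin{enumerate}
\item[(i)] If $\gamma^2<2$, then $M^r$ converges to a random measure $M$ with values in the non-negative Hermitian matrices.
\item[(ii)] If $\gamma^2\ge2$, then $M^r\to0$. If $\gamma^2=2$, then $\big(\ln\frac1{1-r}\big)^{1/2}M^r$ converges to such a random measure, again denoted by $M$.
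\item[(iii)] For $\gamma^2\le2$, the law of $M$ is invariant under conjugation by $\varrho(G)$, and $\tr M$ has full support and no atoms. Moreover, as measures on $\T$,
\begin{equation}\label{exact}
\langle v,Mv\rangle=c\,\prod_{\alpha>0}\Gamma_\alpha^{-(\lambda,\alpha)/b}\;\cM_\gamma .
\end{equation}
Here $c\in(0,\infty)$ is deterministic, $\Gamma_\alpha$ is a Gamma variable of shape $1-(\rho,\alpha)/b$, and $\cM_\gamma$ and the $\Gamma_\alpha$ are mutually independent.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{moments}
Let $\gamma^2<2$ and $q_*=\min\big(\frac2{\gamma^2},\frac{k+1}{(\lambda,\vartheta)}\big)$. For every real $q<q_*$,
\begin{equation}\label{FB}
\E\big[\langle v,M(\T)v\rangle^q\big]=c^q\,\frac{\Gamma(1-q\gamma^2/2)}{\Gamma(1-\gamma^2/2)^q}\,\prod_{\alpha>0}\frac{\Gamma\big(1-(\rho+q\lambda,\alpha)/b\big)}{\Gamma\big(1-(\rho,\alpha)/b\big)} .
\end{equation}
For $0<q<q_*$, uniformly over arcs $I$,
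\[
\E\big[\tr (M(I)^q)\big]\asymp|I|^{\zeta(q)},\qquad \zeta(q)=\Big(1+\frac{\gamma^2}2\Big)q-\frac{\gamma^2}2q^2 .
\]
For $q\ge q_*$ this expectation is infinite.
\end{corollary}

The transition therefore occurs at $\gamma^2=2d$ with $d=1$, and the spectrum is the quadratic one of \cite{CRV}. There is no logarithmic factor. Non-commutativity shows instead in the product over the roots, which can shorten the range of finite moments. We do not compute $c$.

\begin{remark}
Take $G=SU(2)$ and $V=\C^3$, so that $\varrho(G)=SO(3)$. The real part of $M$ is then an isotropic measure with values in the real symmetric $3\times3$ matrices. Here $\gamma^2=4/(k+2)$, the transition is at $k=0$, and $q_*=(k+1)/2$. For $0<k\le1$ the chaos is non-trivial and has infinite mean.
\end{remark}

\begin{remark}
With $\kappa=-k-2h^\vee$, the exponent $\Delta$ is the one of \cite{Bav2}, and the range considered there is $k>0$, $\gamma^2<1$. That note starts from an integration by parts formula for right multiplication, which moves $f(0)$, and we use none of its results. Moments depend on how the constant matrix is fixed. Under \eqref{ward}, Propositions \ref{coords} and \ref{factor} give $\E\|\varrho(f(z))v\|^2=\infty$ for $z\neq0$ as soon as $(\lambda,\vartheta)\ge k+1$. So the one-point formula of \cite{Bav2} does not hold for our measures, and we do not claim that the two set-ups coincide. The choice of constant is irrelevant for (i) and (ii): replacing $f$ by $fg$, for any random $g\in G_\C$, replaces $M$ by $\varrho(g)^*M\varrho(g)$.
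\end{remark}

\section{Proofs of the main results}

We write $gv$ for $\varrho(g)v$. The first three subsections apply to every non-zero dominant weight $\lambda$, and we add a subscript $\lambda$ when several weights are involved.

\subsection{Joint law of the root coordinates}

Choose a Hermitian $\mu\in\fh$ such that the numbers $n/(\alpha,\mu)$, for $n\ge1$ and $\alpha>0$, are positive and pairwise distinct. List them as $t_1<t_2<\cdots$, with $t_j=n_j/(\alpha_j,\mu)$, and put $t_0=0$. Then $t_j\asymp j$, and a unit interval contains a bounded number of the $t_j$.

Choose root vectors with $e_{-\alpha}=e_\alpha^*$ and $[e_\alpha,e_{-\alpha}]=\alpha^\vee$. Let $\iota_j$ be the homomorphism from $SL_2(\C)$ to loops whose derivative sends the upper and lower elementary matrices to $e_{\alpha_j}z^{-n_j}$ and $e_{-\alpha_j}z^{n_j}$. Set $x_j(\eta)=\exp(\eta e_{-\alpha_j}z^{n_j})$, $y_j(\eta)=\exp(\eta e_{\alpha_j}z^{-n_j})$ and
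\begin{equation}\label{defu}
u_j(\eta)=\iota_j\left(\frac1{\sqrt{1+|\eta|^2}}\begin{pmatrix}1&-\bar\eta\\ \eta&1\end{pmatrix}\right)=x_j(\eta)\,(1+|\eta|^2)^{-\alpha_j^\vee/2}\,y_j(-\bar\eta).
\end{equation}

Give $\fg_\beta z^n$ the \emph{$t$-degree} $n+t(\beta,\mu)$, where $\beta$ is a root or $0$ and $\fg_0=\fh$. For $t_j<t<t_{j+1}$, let $U_j$ be the group of exponentials of formal Laurent series of positive $t$-degree. Let $\cP_j=\cP\cap U_j$, so that $\cP_0=\cP$. The standard properties of these groups are listed in Lemma \ref{iwahori}.

Let $g\in\cP_{j-1}$. By Lemma \ref{iwahori}(a), $g=x_j(\eta)g_1$ with $\eta\in\C$ and $g_1\in U_{j-1}\cap U_j$. Write \eqref{defu} as $u_j(\eta)=x_j(\eta)B$. Then $B^{-1}g_1B\in U_j$, and Lemma \ref{iwahori}(b) gives
\[
u_j(\eta)^{-1}g=g_+\,g_-B^{-1},\qquad g_+\in\cP_j,\quad g_-\in\exp\fn_+[z^{-1}].
\]
The map $g\mapsto(\eta,g_+)$ is a bijection from $\cP_{j-1}$ to $\C\times\cP_j$, with inverse $(\eta,g_+)\mapsto u_j(\eta)\cdot g_+$. In both directions it multiplies on each side by Laurent polynomials of bounded degree, which depend smoothly on finitely many Taylor coefficients. So it preserves boundedness and smoothness in each $\mathcal H_r$.

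Iterating from $f^{(0)}=f$, we obtain coordinates $\eta_1,\eta_2,\dots$ and remainders $f^{(j)}\in\cP_j$. With $u_j=u_j(\eta_j)$, we have
\begin{equation}\label{strip}
fv=Z_{t_j}^{1/2}\,u_1\cdots u_j\,f^{(j)}v,\qquad\text{where } Z_s=\prod_{t_i\le s}(1+|\eta_i|^2)^{(\lambda,\alpha_i^\vee)} .
\end{equation}
The rotation $f(z)\mapsto f(e^{i\theta}z)$ acts by $\eta_j\mapsto e^{in_j\theta}\eta_j$.

\begin{proposition}\label{coords}
For every $j$, the variables $\eta_1,\dots,\eta_j,f^{(j)}$ are independent, and $\eta_j$ has density
\[
\frac{p_j}\pi(1+|\eta|^2)^{-1-p_j},\qquad p_j=\frac2{|\alpha_j|^2}\big(n_jb-(\rho,\alpha_j)\big)>0 .
\]
\end{proposition}

\begin{proof}
We argue by induction. Write $y=(\eta_1,\dots,\eta_{j-1})$, $g=f^{(j-1)}$ and $\eta=\eta_j$, and let
\[
\xi=d\iota_j\begin{pmatrix}ia&-\bar w\\ w&-ia\end{pmatrix},\qquad a\in\mathbb R,\ w\in\C .
\]
Degrees are $t_j$-degrees in this proof. The loop $\xi$ has degree $0$, and $g$ is $x_j(\eta)$ times the exponential of a series of positive degree. Hence $\xi^g=g^{-1}\xi g$ has non-negative degree, its constant Cartan component is $(ia-\bar w\eta)\alpha_j^\vee$, and
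\[
c_\xi(g)=-\frac{2n_j}{|\alpha_j|^2}\,\bar w\eta .
\]
In particular $D_\xi$ is tangent to $\cP_{j-1}=\{y=0\}$, so that $D_\xi y=L(g)y+O(|y|^2)$, uniformly on bounded sets.

We compute the trace of $L=L(g)$. The root vectors with a positive power of $z$ and a negative degree span $\fm=\bigoplus_{i<j}\C e_{-\alpha_i}z^{n_i}$. Let $\Pi$ be the projection on $\fm$. For any Laurent polynomial $Y$, the class of $D_Yg$ in the normal space of $\cP_{j-1}$ is $\Pi(g^{-1}Yg)$. It vanishes for $Y=e_{\alpha_i}z^{-n_i}$, $i<j$, since this loop has positive degree. By \eqref{defu}, the coordinate $y$ thus corresponds at first order to the normal vector $D_Yg$ with $Y=\sum_{i<j}\eta_ie_{-\alpha_i}z^{n_i}\in\fm$.

The map $SY=\Pi(g^{-1}Yg)$ is unipotent on $\fm$, and the flow of $D_\xi$ transports $D_Y$ to $D_{\Ad(e^{t\xi})Y}$. Therefore
\[
SLY=\Pi[\xi^g,g^{-1}Yg]=\Pi[\xi^g,SY],
\]
because $g^{-1}Yg-SY$ has non-negative degree. So $L$ is conjugate to $\Pi\ad\xi^g$ on $\fm$, and its complex trace is $(\bar w\eta-ia)\sum_{i<j}(\alpha_i,\alpha_j^\vee)$.

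Apply \eqref{ward} to $\epsilon^{-2(j-1)}\chi(y/\epsilon)\Phi(g)$, where $\chi\in C_c^\infty$ has integral one and $\Phi$ is a test function. By induction, $y$ is independent of $g$ and has a continuous positive density. Also $\int Ly\cdot\nabla\chi\,dy=-2\Re\tr L$. Letting $\epsilon\to0$ and using Lemma \ref{iwahori}(c), we get
\[
\E\big[D_\xi\Phi(g)-2(p_j-1)\Re(\bar w\eta)\,\Phi(g)\big]=0 .
\]
For $j=1$ this is \eqref{ward} itself. Since $D_\xi\ln(1+|\eta|^2)=2\Re(\bar w\eta)$, the measure $(1+|\eta|^2)^{p_j-1}\mathrm{Law}(g)$ is annihilated by all these vector fields.

Now lift this measure by writing $g=(u_j(\eta)h)\cdot(h^{-1}\cdot f^{(j)})$, with $h$ uniform in the diagonal circle of $\iota_j(SU(2))$. We obtain a measure on $\Omega\times\cP_j$, where $\Omega$ is a connected open subset of $SU(2)$ of full measure. It is annihilated by the right-invariant vector fields on $\Omega$, so it is the product of the Haar measure and a measure on $\cP_j$. The second factor is invariant under the circle, by construction of the lift. Hence, under the weighted measure, $\eta$ has density proportional to $(1+|\eta|^2)^{-2}$ and is independent of $f^{(j)}$. Removing the weight completes the induction. Finally, $p_j>0$ because $b-(\rho,\alpha_j)\ge k+1$.
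\end{proof}

\subsection{Factorization of a highest weight column}

Let $Q=(\lambda,\mu)-\mu$, acting on $V$. It is non-negative, with kernel $\C v$. Let $q_0$ and $q_1$ be its smallest and largest non-zero eigenvalues. Fix a branch of $\ln z$. On $V$ we have $u_i(z)=z^{t_iQ}R_iz^{-t_iQ}$, where $R_i=u_i(1)$ is unitary. For $0\le s\le s'$, define the ordered products
\[
P_{s,s'}=z^{-sQ}\Big(\prod_{s<t_i\le s'}u_i\Big)z^{s'Q},\qquad \widehat P_{s,s'}=(Z_{s'}/Z_s)^{1/2}P_{s,s'} .
\]
Thus $P_{s,s'}$ is an alternating product of the unitary matrices $R_i$ and of contractions $z^{tQ}$, whose exponents $t$ add up to $s'-s$. We always write $|z|=r=e^{-1/\tau}$ with $r\ge1/2$. Then
\begin{equation}\label{contract}
e^{-q_1(s'-s)/\tau}\|w\|\le\|P_{s,s'}w\|\le\|w\|\qquad(w\in V).
\end{equation}

\begin{lemma}\label{L2}
There are constants $\Lambda_0\geq1$ and $C$ such that, for $\Lambda_0\tau\le s\le s'$ and $w\in V$,
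\[
\E\|\widehat P_{s,s'}w\|^2\le2\|w\|^2,\qquad \E\|\widehat P_{s,s'}v-v\|^2\le C\tau/s .
\]
\end{lemma}

\begin{proof}
The random factors of $\widehat P$ are $A_i=R_i/\langle v,R_iv\rangle$. Since $p_i\asymp i$, for large $i$ we have $\E\|A_i-1\|^2\le C/i$ and $\E\langle v,R_iv\rangle^{-2}\le1+C/i$. The phase of $\eta_i$ is uniform, so $\E A_i$ commutes with $\fh$. Therefore it fixes $v$ and preserves $v^\perp$. For a fixed vector $w=av+w^\perp$, it follows that
\[
|a|^2\le\E|\langle v,A_iw\rangle|^2\le|a|^2+\frac Ci\|w^\perp\|^2,\qquad \E\|(A_iw)^\perp\|^2\le\|w^\perp\|^2+\frac Ci\|w\|^2 .
\]
Take $\|w\|=1$, and let $x(s)$ and $y(s)$ be the second moments of the components of $\widehat P_{s,s'}w$ along $v$ and $v^\perp$. As $s$ decreases between two of the $t_i$, $x$ is constant and $y$ decays at rate at least $2q_0/\tau$. At $t_i$, they increase by at most $Cy/i$ and $C(x+y)/i$ respectively. As long as $x+y\le2$, summing these bounds gives
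\[
y(s)\le e^{-2q_0(s'-s)/\tau}y(s')+C\tau/s,\qquad x(s)\le x(s')+C\tau/s .
\]
For large $\Lambda_0$, the condition $x+y\le2$ thus persists down to $s=\Lambda_0\tau$. For $w=v$ we have $\E\widehat P_{s,s'}v=v$, so the second quantity in the statement equals $x(s)+y(s)-1\le C\tau/s$.
\end{proof}

Apply \eqref{strip} to the element of $\cP$ which has the coordinates $\eta_i$ for $s<t_i\le s'$, zero coordinates before, and remainder $1$. It shows that $z^{sQ}\widehat P_{s,s'}v$ is a polynomial in $z$, equal to $v$ at the origin. For $s\ge\Lambda_0\tau$ it is a martingale in $s'$, bounded in $L^2$ with values in the Hardy space of $r\D$. So it converges almost surely. Smaller values of $s$ follow by multiplying by finitely many $u_i$ and using the maximum principle. We may therefore define
\[
\Psi_s=\lim_{s'\to\infty}\widehat P_{s,s'}v,\qquad\Theta=\Psi_0 .
\]
These are functions of $(\eta_i)$ only, $z^{sQ}\Psi_s$ is holomorphic on $\D$, and
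\begin{equation}\label{Psi}
\Psi_s=\widehat P_{s,s'}\Psi_{s'},\qquad \E\|\Psi_s-v\|^2\le C\tau/s\quad(s\ge\Lambda_0\tau).
\end{equation}
The holomorphic function $\langle v,\Psi_s\rangle$ tends to $1$ in probability as $s\to\infty$, locally uniformly on $\D$. By the first identity in \eqref{Psi}, $\Theta$ almost surely has no zero in $\D$.

\begin{proposition}\label{factor}
There is a holomorphic function $\varphi:\D\to\fh$, with $\varphi(0)=0$ and independent of the sequence $(\eta_i)$, such that for every dominant $\lambda$
\[
fv_\lambda=e^{(\lambda,\varphi)}\,\Theta_\lambda .
\]
\end{proposition}

\begin{proof}
Let $f^{[n]}\in\cP$ have coordinates $\eta_1,\dots,\eta_n$ and remainder $1$, so that $f^{[n]}v\to\Theta$. By \eqref{defu}, Lemma \ref{iwahori}(a) and induction, $u_1\cdots u_n\in x\,e^{\fh}U_n$ for some $x\in x_1(\C)\cdots x_n(\C)\subset\cP$. By Lemma \ref{iwahori}(b), both $f$ and $f^{[n]}$ then lie in $x\cP_n$. For $g\in\cP_n$, the component of $gv$ orthogonal to $v$ is $O(z^{q_0t_n})$. Hence $fv$ and $f^{[n]}v$ are proportional power series up to that order. In the limit, $fv$ and $\Theta$ are proportional.

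Neither vector vanishes on $\D$, so their ratio is the exponential of a holomorphic function which is zero at the origin. This function is additive in $\lambda$, because $\langle v_\lambda,gv_\lambda\rangle$ is multiplicative in $\lambda$ for $g\in G_\C$. This defines $\varphi$.

The same construction applies to $f^{(n)}$, whose first $n$ coordinates vanish. By \eqref{strip} and \eqref{Psi}, it gives the same function $\varphi$. So $\varphi$ is a function of $f^{(n)}$, and it is independent of $\eta_1,\dots,\eta_n$ for every $n$.
\end{proof}

\subsection{Computation of the renormalization}

By Proposition \ref{coords}, the variables $\mathcal E_{\alpha_i,n_i}=p_i\ln(1+|\eta_i|^2)$ are independent standard exponentials, and
\[
\ln Z_s=\sum_{\alpha>0}\frac{(\lambda,\alpha)}b\sum_{1\le n\le s(\alpha,\mu)}\frac{\mathcal E_{\alpha,n}}{n-(\rho,\alpha)/b}.
\]
The inner sum up to $n$, minus $\ln n$, converges almost surely, since the variances are summable. Call the limit $-\ln\Gamma_\alpha$. Computing Laplace transforms with Euler's product formula shows that $\Gamma_\alpha$ is a Gamma variable of shape $1-(\rho,\alpha)/b$. Hence, almost surely, for a constant $c_1>0$,
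\begin{equation}\label{Zlim}
s^{-\sigma}Z_s\to c_1Z,\qquad\text{where }\sigma=\frac{2(\lambda,\rho)}b,\quad Z=\prod_{\alpha>0}\Gamma_\alpha^{-(\lambda,\alpha)/b}.
\end{equation}
The next proposition says that $Z$ is all that remains of $\Theta$ at the boundary.

\begin{proposition}\label{average}
There is a constant $c\in(0,\infty)$ with the following property. Let $m_r$ be random finite measures on $\T$, independent of $(\eta_i)$, which converge weakly in probability to a measure $m$ without atoms. Then
\[
(1-r^2)^\sigma\|\Theta(re^{i\theta})\|^2\,m_r(d\theta)\to cZ\,m(d\theta)
\]
weakly in probability. Moreover $\ln\|\Theta(re^{i\theta})\|$ is integrable for $r\ge1/2$, and for every integer $l\ge1$,
\[
\int e^{-il\theta}\ln\|\Theta(re^{i\theta})\|^2\,d\theta\to0\quad\text{in }L^1 .
\]
\end{proposition}

\begin{proof}
Put $s_0=\Lambda_0\tau$ and
\[
W_r(\theta)=\frac{\|\Theta(re^{i\theta})\|^2}{Z_{s_0}}=\|P_{0,s_0}\Psi_{s_0}\|^2 .
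\]
The law of $W_r(\theta)$ does not depend on $\theta$, and $\E W_r\le2$.

\emph{Step 1: truncation.} For $0<\epsilon<1$ and $\Lambda>\Lambda_0$, let
\[
\widetilde W_r(\theta)=(\Lambda/\Lambda_0)^\sigma\|P_{\epsilon\tau,\Lambda\tau}v\|^2 ,
\]
which is bounded. We pass from $W_r$ to $\widetilde W_r$ in three moves.
\begin{itemize}
\item Removing $P_{0,\epsilon\tau}$ costs a factor $e^{O(\epsilon)}$, by \eqref{contract}.
\item Replacing $\Psi_{s_0}$ by $\widehat P_{s_0,\Lambda\tau}v$ creates the error $\widehat P_{s_0,\Lambda\tau}(\Psi_{\Lambda\tau}-v)$. Its second moment is at most $C/\Lambda$, by Lemma \ref{L2}, \eqref{Psi} and independence.
\item The ratio $Z_{\Lambda\tau}/Z_{s_0}$ tends to $(\Lambda/\Lambda_0)^\sigma$ almost surely, and it is bounded in $L^2$ as $r\to1$.
\end{itemize}
Therefore
\begin{equation}\label{approx}
\limsup_{r\to1}\E|W_r-\widetilde W_r|\le C(\epsilon+\Lambda^{-1/2}),
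\end{equation}
and $W_r$ is uniformly integrable as $r\to1$.

So is $\ln W_r$. Indeed, \eqref{contract} gives $W_r\ge e^{-2q_1\Lambda}|a|^2$ with $a=\langle v,\Psi_{\Lambda\tau}\rangle$. The function $a$ is holomorphic and equals $1$ at the origin. By Jensen's formula and rotation invariance, $\E\ln_-|a|\le\E\ln_+|a|\le\E|a-1|\le C\Lambda^{-1/2}$. This also proves that $\ln\|\Theta\|$ is integrable.

\emph{Step 2: decorrelation.} Fix $\delta>0$. We claim that, uniformly over angles $\theta,\theta'$ at distance at least $\delta$ on $\T$, the pair $(\widetilde W_r(\theta),\widetilde W_r(\theta'))$ converges in law to a pair of independent copies of one variable.

The variable $\widetilde W_r(\theta)$ is obtained from $\widetilde W_r(0)$ by the substitution $\eta_i\mapsto e^{in_i\theta}\eta_i$. So a joint moment of the pair is a matrix coefficient of an expected ordered product in $\pi\otimes\pi'$, where $\pi$ and $\pi'$ are tensor powers of $V\otimes\overline V$. By independence, we can take the expectation factor by factor. We have $R_i=\exp(\eta_ie_{-\alpha_i}-\bar\eta_ie_{\alpha_i})+O(|\eta_i|^3)$, the phase of $\eta_i$ is uniform, and $\E|\eta_i|^2=1/(p_i-1)$. Thus the factor of index $i$ has expectation
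\[
1+\frac1{p_i}\Big(K_{\alpha_i}\otimes1+1\otimes K'_{\alpha_i}+e^{in_i(\theta-\theta')}B_{\alpha_i}+e^{-in_i(\theta-\theta')}B'_{\alpha_i}\Big)+O(p_i^{-3/2}),
\]
for matrices $K_\alpha,K'_\alpha,B_\alpha,B'_\alpha$ which depend only on $\alpha,\pi,\pi'$. There are $O(\tau)$ factors, each equal to $1+O(1/\tau)$, and the same is true of the deterministic factors $r^{(t_{i+1}-t_i)Q}$.

Consider a window $s\tau<t_i\le s'\tau$ with $\epsilon\le s<s'\le\Lambda$. For a given root $\alpha$, the integers $n_i$ are consecutive and $1/p_i$ is monotone. By Abel summation, the oscillating terms add up to $O(1/(\delta\tau))$. The sum of the $1/p_i$ tends to $\frac{|\alpha|^2}{2b}\ln(s'/s)$. On a window of length $s'-s=h$, the product equals $1$ plus the sum of its first-order terms, up to $O(h^2)+o(1)$. Cutting $[\epsilon,\Lambda]$ into such windows and letting $h\to0$, we see that the whole product converges to the solution of a linear differential equation. Its generator has the form $\mathcal K(s)\otimes1+1\otimes\mathcal K'(s)$ and does not involve the angles. This solution is a tensor product, so the joint moments converge and factorize. The variables are bounded, and the claim follows.

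By \eqref{approx}, the same claim holds for $W_r$, with some limit variable $W$. By Step 1, $W$ and $\ln W$ are integrable. In particular $0<\E W<\infty$.

\emph{Step 3: averaging.} Let $\phi$ be a bounded continuous function on $[0,\infty)$, and let $g$ be continuous on $\T$. Conditionally on $m_r$, the second moment of $\int(\phi(W_r)-\E\phi(W))\,g\,dm_r$ is at most
\[
o(1)\,m_r(\T)^2+C\,m_r^{\otimes2}\big(\operatorname{dist}(\theta,\theta')\le\delta\big).
\]
As $m$ has no atoms, this tends to $0$ in probability when $r\to1$ and then $\delta\to0$. By uniform integrability, the integral still tends to $0$ for $\phi(x)=x$ and $\phi(x)=\ln x$, and it does so in $L^1$ when $m_r$ is the Lebesgue measure. The first choice, together with \eqref{Zlim} and $1-r^2\sim2/\tau$, gives the first assertion with $c=c_1(2\Lambda_0)^\sigma\,\E W$. The second gives the last assertion, since $Z_{s_0}$ does not depend on $\theta$.
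\end{proof}

\subsection{Law of the scalar factor}

\begin{proposition}\label{gauss}
The Taylor coefficients $\varphi_m$, $m\ge1$, are independent, and $\varphi_m$ has density proportional to $e^{-bm|\varphi_m|^2}$ on $\fh$.
\end{proposition}

\begin{proof}
We build a vector field which translates $\varphi_m$, and we compute its divergence.

\emph{Step 1: the vector field.} Write the Gauss decomposition $f=n_-e^{\ell}n_+$ in formal power series. The coefficients of the three factors are polynomials in those of $f$. We have $fv_\lambda=e^{(\lambda,\ell)}n_-v_\lambda$. Fix $m\ge1$ and $X\in\fh$, and set
\[
A=z^{-m}\Ad(n_-)X,\qquad a=A_{\le0},\qquad \xi(f)=a-a^*\in L\fg,\qquad \cV f=D_{\xi(f)}f,
\]
where $a^*(z)=a(1/\bar z)^*$. The constant term of $A$ lies in $\fn_-$. So $\xi-A$ is a power series with constant term in $\fn_+$. Since $f^{-1}Af=z^{-m}\Ad(n_+^{-1})X$, we obtain
\begin{equation}\label{Vf}
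\cV f=\xi f-fY\quad\text{with }Y\in Xz^{-m}+\fn_+[z^{-1}],\qquad \cV(fv_\lambda)=\big(\xi-(\lambda,X)z^{-m}\big)fv_\lambda .
\end{equation}

\emph{Step 2: its divergence.} We show that, for every test function $\Phi$,
\begin{equation}\label{wardV}
\E\big[\cV\Phi+2bm\Re(X,\ell_m)\,\Phi\big]=0 .
\end{equation}
The Cartan component of $J=n_-^{-1}f'f^{-1}n_-$ is $\ell'$. Hence $c_{\xi}(f)=\Res(A,f'f^{-1})=m(X,\ell_m)$.

Let $\mathfrak s$ be the space of polynomials in $z^{-1}$ of degree at most $m$, with values in $\fg_\C$ and constant term in $\fn_-$. Expand $a$ in a real basis of $\mathfrak s$, and apply \eqref{ward} to $\Phi$ times each coefficient. This produces $2k\Re c_\xi$, plus the real trace of the map $w\mapsto da(D_{w-w^*}f)$ on $\mathfrak s$. As $a$ is holomorphic in $f$, the part coming from $w^*$ is antilinear and has trace zero. There remains twice the real part of the complex trace of $w\mapsto da(D_wf)$.

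Let $\Xi$ be the operator on $\fg_\C$ which multiplies $e_{-\alpha}$ by $(\alpha,X)$ for $\alpha>0$, and vanishes on $\fh\oplus\fn_+$. Under a variation $\delta f$, the series $n_-^{-1}\delta n_-$ is the $\fn_-$ component of $\Ad(e^\ell n_+)(f^{-1}\delta f)$. Therefore
\[
da(D_wf)=\big(K\,(Hw)_{>0}\big)_{\le0},\qquad K=z^{-m}\Ad(n_-)\,\Xi\,\Ad(e^\ell n_+),\quad H=\Ad(f^{-1}).
\]
This operator maps all of $\fg_\C[z^{-1}]$ into $\mathfrak s$, so we may compute its trace on $\fg_\C[z^{-1}]$. Using \eqref{coxeter}, the trace is
\[
\sum_{n\ge1}n\tr(K_{-n}H_n)=\Res\tr(KH')=-\Res z^{-m}\tr(\Xi\ad J)=h^\vee m(X,\ell_m).
\]
As $b=k+h^\vee$, this proves \eqref{wardV}.

\emph{Step 3: observables and cut-offs.} Let $\omega$ run over the fundamental weights. For $l\geq1$ and $r\ge1/2$, define $\varphi_l^r\in\fh$ and $\cN$ by
\[
(\omega,\varphi^r_l)=r^{-l}\int e^{-il\theta}\ln\|f(re^{i\theta})v_\omega\|^2\frac{d\theta}{2\pi},\qquad \cN=\sum_\omega\int\ln\|f(\tfrac12e^{i\theta})v_\omega\|^2\frac{d\theta}{2\pi}.
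\]
By Propositions \ref{factor} and \ref{average}, $\varphi_l^r-\varphi_l$ is integrable and tends to $0$ in $L^1$. Each term of $\cN$ is non-negative, by subharmonicity. By the mean value property, $\cN$ is a rotation invariant function of $(\eta_i)$.

On $\frac12\D$, divide $fv_\omega$ by the scalar outer function which has boundary modulus $\|fv_\omega\|$ and is positive at $0$. The quotient has norm at most $1$, and its value at $0$ is a multiple of $v_\omega$ of norm at least $e^{-\cN/2}$. By Cauchy's estimates, on $\{\cN\le R\}$ every Taylor coefficient of $n_-v_\omega$ is bounded, and so is $\ell_m-\varphi_m^{1/2}$. The vectors $n_-v_\omega$ determine $n_-$ polynomially, so $\xi(f)$ is bounded there too.

Since $\xi$ is anti-Hermitian on $\T$, \eqref{Vf} shows that, uniformly on $\{\cN\le R\}$,
\begin{equation}\label{shift}
\cV\varphi_l^r=-X^*\,\mathbf 1_{l=m}+O(1-r).
\end{equation}
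It also shows that $\cV\cN$ is a function of $(\eta_i)$, bounded on $\{\cN\le R\}$.

Take $\Phi=\chi(\cN)\,g(\varphi_1^r,\dots,\varphi_n^r)$, with $n\ge m$ and $\chi,g$ smooth and compactly supported. By the above, $\cV\Phi$ is bounded and $\ell_m\Phi$ is integrable. We check that \eqref{wardV} holds for $\Phi$, although its support is not bounded.

Let $f^1,\dots,f^N$ be the columns of $f$. By \eqref{Vf},
\[
\cV f^i=(\xi-X_{ii}z^{-m})f^i-\sum_{j<i}f^jY_{ji}.
\]
The left side is a power series without constant term, and the upper left $(i-1)\times(i-1)$ block of $f$ is $1+O(z)$. So this identity determines the $Y_{ji}$ as linear functions of $f^i$, with coefficients polynomial in those of $\xi$ and $f^1,\dots,f^{i-1}$. Hence $\|\cV f^i\|_r\le C\|f^i\|_r$, where $C$ depends only on bounds for $\xi$ and for the previous columns.

Multiply $\Phi$ by $\prod_i\chi_0(R_i^{-1}\ln\|f^i\|_r^2)$, where $\chi_0\in C_c^\infty$ equals $1$ near $0$. The result is a test function. The term in which $\cV$ falls on the $i$-th factor is bounded by $C(R_1,\dots,R_{i-1})/R_i$. Letting $R_N\to\infty$, then $R_{N-1}\to\infty$, and so on, we obtain \eqref{wardV} for $\Phi$.

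\emph{Step 4: conclusion.} Let $r\to1$, and write $\partial g$ for the derivative of $g$ in the variable $\varphi_m$ along $X^*$. By \eqref{shift} and the $L^1$ convergence of $\varphi^r_l-\varphi_l$,
\[
\E\Big[\chi(\cN)\big(2bm\Re(X,\varphi_m)\,g(\varphi)-\partial g(\varphi)\big)\Big]+\E\big[g(\varphi)\,S_X\big]=0,
\]
where
\[
S_X=\chi'(\cN)\,\cV\cN+2bm\,\chi(\cN)\Re(X,\ell_m-\varphi_m).
\]
The variable $S_X$ is an integrable function of $(\eta_i)$. The rotation by $\pi/m$ preserves the law of $(\eta_i)$ and turns $S_X$ into $S_{-X}=-S_X$, so $\E S_X=0$. As $\varphi$ is independent of $(\eta_i)$, we get
\[
\E[\partial g(\varphi)]=2bm\,\E\big[\Re(X,\varphi_m)\,g(\varphi)\big]
\]
for all $m\le n$, $X$ and $g$. This says that the law of $(\varphi_1,\dots,\varphi_n)$, multiplied by $\exp(b\sum_m m|\varphi_m|^2)$, has zero gradient in the sense of distributions. It is therefore a multiple of the Lebesgue measure.
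\end{proof}

\subsection{Convergence of the chaos and computation of the moments}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{gauss}, the field $2\Re(\lambda,\varphi)$ is centred Gaussian, with covariance $\gamma^2\ln\frac1{|1-z\bar w|}$. Since $\Delta=\sigma+\gamma^2/2$, Proposition \ref{factor} gives
\[
\langle v,M^rv\rangle=(1-r^2)^\sigma\|\Theta(re^{i\theta})\|^2\,m_r(d\theta),\qquad m_r(d\theta)=(1-r^2)^{\gamma^2/2}e^{2\Re(\lambda,\varphi(re^{i\theta}))}\frac{d\theta}{2\pi},
\]
and $m_r$ is independent of $(\eta_i)$. Apply Proposition \ref{average} to $m_r$, and also to $(\ln\frac1{1-r})^{1/2}m_r$ when $\gamma^2=2$. With Lemma \ref{scalar}, this proves the stated convergences for $\langle v,M^rv\rangle$, and it proves \eqref{exact}.

By invariance under conjugation, the same holds with $gv$ in place of $v$, for each $g\in G$. The linear forms $B\mapsto\langle gv,Bgv\rangle$, $g\in G$, separate the points of $\operatorname{End}(V)$. Indeed, if they all vanish at $B$, then $\langle gv,Bgv\rangle=0$ for all $g\in G_\C$, since $G_\C v\subset\C\,Gv$. This expression is the restriction to the diagonal of $\langle g_1v,Bg_2v\rangle$, which is antiholomorphic in $g_1$ and holomorphic in $g_2$. So the latter vanishes identically, and $B=0$ by irreducibility.

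We can thus choose finitely many $g_j\in G$ for which these forms span the dual of $\operatorname{End}(V)$. Every entry of $M^r$ is a fixed linear combination of the measures $\langle g_jv,M^rg_jv\rangle$, and therefore converges. Moreover
\begin{equation}\label{trace}
\tr B\asymp\sum_j\langle g_jv,Bg_jv\rangle\qquad\text{for }B\ge0 .
\end{equation}
Hence $\tr M$ has full support and no atoms. Invariance under conjugation passes to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{moments}]
A Gamma variable of shape $a$ has moment $\Gamma(a-s)/\Gamma(a)$ of order $-s$ when $s<a$, and an infinite one otherwise. So $\E Z^q$ is finite if and only if $(\rho+q\lambda,\alpha)<b$ for all $\alpha>0$. For $q>0$ the strongest of these conditions is given by $\alpha=\vartheta$, and it reads $q(\lambda,\vartheta)<k+1$. Formula \eqref{FB} now follows from \eqref{exact} and Lemma \ref{scalar}(c). By \eqref{trace} and isotropy, for $q>0$,
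\[
\E\big[\tr(M(I)^q)\big]\asymp\E\big[\langle v,M(I)v\rangle^q\big]=c^q\,\E[Z^q]\,\E[\cM_\gamma(I)^q],
\]
and we use Lemma \ref{scalar}(c) again.
\end{proof}

\appendix
\section{Appendix}

\subsection{Construction of the unitarising measures of $SU(N)$}

We prove Proposition \ref{exist}. The model is a periodic version of the correlation matrices with independent partial correlations of \cite{LKJ}. Its scalar analogue is the sequence of Verblunsky coefficients used in \cite{CN}.

\emph{Step 1: the model.} Identify a loop $\sum_nA_nz^n$ with the $\Z\times\Z$ matrix such that $A_{p+nN,q}=(A_n)_{pq}$ for $1\le p,q\le N$ and $A_{p+N,q+N}=A_{p,q}$. We call such matrices periodic. For $1\le i\le N$, let $SU(2)_i$ act simultaneously on all the pairs of indices $(i,i+1)+N\Z$. The Lie algebras of these $N$ groups generate $L\fg$.

Let $(X_p)_{p\in\Z}$ be linearly independent vectors in a Hilbert space, with a periodic Gram matrix $\Sigma$. Let $D[p,q]$ be the Gram determinant of $X_p,\dots,X_q$, equal to $1$ for an empty list. For $p<q$, let $a(p,q)$ be the partial correlation of $X_p$ and $X_q$ given $X_{p+1},\dots,X_{q-1}$. Given the entries closer to the diagonal, $\Sigma_{pq}$ ranges over a disc, and $a(p,q)\in\D$ is its normalized position in that disc. The radius $R$ of the disc and $a(p,q)$ satisfy
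\begin{equation}\label{schur}
R^2=\frac{D[p,q-1]\,D[p+1,q]}{D[p+1,q-1]^2},\qquad 1-|a(p,q)|^2=\frac{D[p,q]\,D[p+1,q-1]}{D[p,q-1]\,D[p+1,q]} .
\end{equation}
The diagonal of $\Sigma$ and the $a(p,q)$ are free parameters \cite{Con}. We take the $a(p,q)$, for $1\le p\le N$ and $q>p$, to be independent, with densities proportional to $(1-|a|^2)^{s(p,q)-1}$, where
\[
s(p,q)=q-p+k\,\#\{j\in N\Z:\ p\le j<q\}>0 .
\]
The function $s$ is additive, and $s(p,p+L)=bL/N+O(1)$.

For each $q$, choose a window $[p(q),q]$, periodically in $q$. Orthonormalize $X_q$ against the other vectors of its window, and write the result as $\sum_jO_{qj}X_j$. The periodic matrix $A$ with entries $A_{qj}=O_{qj}/O_{jj}$ is unit lower triangular. It does not depend on the norms of the $X_p$.

\emph{Step 2: convergence.} We show that $A(z)$ converges almost surely, locally uniformly on $\D$, when all the windows have length $L+O(1)$ and $L\to\infty$. Take $\|X_p\|=1$. Let $w_L(q)$ be the row of $O$ for the window $[q-L,q]$, indexed by the lag $q-j$. Let $\tilde w_L(q)$ be the analogous row obtained by orthonormalizing $X_{q-L}$ in the same window. Let $S$ be the shift of the lag by one. Put $a=a(q-L,q)$, conjugated if necessary, and $\beta_L(q)=(1-|a|^2)^{1/2}$. The Gram--Schmidt procedure gives
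\[
\beta_L(q)w_L(q)=w_{L-1}(q)-aS\tilde w_{L-1}(q-1),\qquad \beta_L(q)\tilde w_L(q)=S\tilde w_{L-1}(q-1)-\bar a\,w_{L-1}(q).
\]
The variables $-2\ln\beta_L(q)$ are independent exponentials, with means $N/(bL)+O(L^{-2})$. So, with $\pi_L(q)=\prod_{l\le L}\beta_l(q)=1/O_{qq}$, the sequence $L^{N/2b}\pi_L(q)$ has a positive limit almost surely. Also $|a|^2=O(\ln L/L)$ almost surely.

Condition on all the moduli $|a(p,q)|$. The phases are uniform, so $\pi_L(q)w_L(q)$ is a martingale in $L$. Use the norm $\|w\|^2=\sum_lr^{2l}|w_l|^2$, in which $S$ has norm $r<1$, and put
\[
x_L=\max_q\E\|\pi_L(q)w_L(q)\|^2,\qquad y_L=L^{-N/b}\max_q\E\|\tilde w_L(q)\|^2 .
\]
The sequence $x_L$ is non-decreasing, and the recursion gives
\[
y_L\le(r^2+o(1))\,y_{L-1}+C\frac{\ln L}Lx_{L-1},\qquad x_L\le x_{L-1}+C\frac{\ln L}Ly_{L-1}.
\]
Hence $y_L\le Cx_L\ln L/L$, and $x_L$ is bounded. The martingales converge, and so does $A(z)$. The limit, still called $A$, does not depend on the choice of windows.

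When the windows of $1,\dots,N$ all start at $1-nN$, the polynomial $A(z)$ is a reversed matrix orthogonal polynomial, up to constant invertible factors. It is therefore invertible on $\D$ \cite{DPS}. By Hurwitz's theorem, so is the limit. We define
\[
f=(\det A)^{-1/N}A\,A(0)^{-1}\in\cP .
\]

\emph{Step 3: covariance.} Fix $i$. Use the windows $[q-L,q]$, except for $q\equiv i+1$ modulo $N$, where we use $[q-L-1,q]$. Consider the substitutions $X_j\mapsto X_j+tX_{j+1}$, made simultaneously for all $j\equiv i$, where $t\in\C$. They act by unipotent linear maps on the entries $\Sigma_{pq}$ with $p$ in the window of $q$, so they preserve the Lebesgue measure. They preserve $D[p,q]$ unless $q\equiv i$.

Let the logarithms of $D[p,p]$, for $p\not\equiv i$, and of $D[i,i+1]/D[i+1,i+1]$ be independent standard Gaussian variables, independent of the $a(p,q)$. These quantities are invariant under the substitutions. By \eqref{schur}, the density of the above entries of $\Sigma$ is an invariant function times
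\[
\prod_pD[p,p]^{-1}\prod_{p<q}D[p,q]^{s(p,q)-1}\,D[p+1,q-1]^{s(p,q)+1}\,\big(D[p,q-1]\,D[p+1,q]\big)^{-s(p,q)} .
\]
The products run over one period, with $p$ in the window of $q$. For $i-L<p\le i$, the exponent of $D[p,i]$ is
\[
s(p,i)+s(p-1,i+1)-s(p-1,i)-s(p,i+1)=0 .
\]
The exponent of $D[i-L,i]$ is $-1-s_i$, where $s_i=s(i,i+1)$.

Each orbit contains exactly one point at which $X_i$ and $X_{i+1}$ are orthogonal modulo $X_{i-L},\dots,X_{i-1}$. Take it as the origin, and let $A^0$ be the corresponding matrix. After rescaling $t$ by a constant depending on the orbit, $D[i-L,i]$ is proportional to $1+|t|^2$. So $\eta=-\bar t$ is independent of $A^0$, with density proportional to $(1+|\eta|^2)^{-1-s_i}$.

The substitution rotates the orthonormalized vectors of indices $i$ and $i+1$ by the element $u(\eta)\in SU(2)_i$ given by the $2\times2$ matrix in \eqref{defu}, and it leaves the others unchanged. Hence $A=u(\eta)A^0B$ with $B$ upper triangular, and $\eta=A_{i+1,i}$. This independence statement passes to the limit $L\to\infty$. The law of $A$ is also invariant under conjugation by constant diagonal unitary matrices. It follows that $(1+|\eta|^2)^{s_i-1}\mathrm{Law}(A)$ is invariant under $SU(2)_i$, acting by left multiplication modulo upper triangular matrices. This action induces the action $u\cdot f$ on $f$.

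For $i<N$ we have $s_i=1$ and $c_\xi=0$. For $i=N$ we have $s_i=1+k$, $\eta=(f_1)_{1N}$, and $D_\xi\ln(1+|\eta|^2)=-2\Re c_\xi$ for $\xi$ in the Lie algebra of $SU(2)_N$. So \eqref{ward} holds for a generating set of $L\fg$. Finally, a direct computation gives
\[
[D_{\xi_1},D_{\xi_2}]=D_{[\xi_2,\xi_1]},\qquad D_{\xi_1}c_{\xi_2}-D_{\xi_2}c_{\xi_1}=c_{[\xi_2,\xi_1]}+\Res(\xi_2,\xi_1'),
\]
and the last term is purely imaginary for $\xi_1,\xi_2\in L\fg$. The operators $D_\xi+2k\Re c_\xi$ preserve test functions. Hence the set of $\xi$ satisfying \eqref{ward} is a Lie algebra, and it is all of $L\fg$.\qed

\subsection{Auxiliary results}

The first lemma gathers known results on scalar chaos. Parts (a) and (b) are in \cite{Kah,RV,DRSV,JS}. In (c), the formula is from \cite{Rem,CN} and the other statements are in \cite{RV}.

\begin{lemma}\label{scalar}
Let $X$ be the centred Gaussian field on $\D$ with covariance $\gamma^2\ln\frac1{|1-z\bar w|}$, and let $m_r=(1-r^2)^{\gamma^2/2}e^{X(re^{i\theta})}\frac{d\theta}{2\pi}$. Limits are weak, in probability.
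\begin{enumerate}
\item[(a)] If $\gamma^2<2$, then $m_r$ converges to a measure $\cM_\gamma$ with full support and no atoms. If $\gamma^2\ge2$, then $m_r\to0$.
\item[(b)] If $\gamma^2=2$, then $(\ln\frac1{1-r})^{1/2}m_r$ converges to a measure $\cM_\gamma$ with full support and no atoms.
\item[(c)] If $\gamma^2<2$ and $q<2/\gamma^2$, then $\E[\cM_\gamma(\T)^q]=\Gamma(1-q\gamma^2/2)\,\Gamma(1-\gamma^2/2)^{-q}$. For arcs $I$, $\E[\cM_\gamma(I)^q]\asymp|I|^{\zeta(q)}$ if $0<q<2/\gamma^2$, and this moment is infinite if $q\ge2/\gamma^2$.
\end{enumerate}
\end{lemma}

The second lemma is standard in the theory of loop groups \cite{Kum}. The ray $t\mu$ crosses the walls of the affine roots $\beta_j=n_j\delta-\alpha_j$ one at a time, and so defines a reduced word in the affine Weyl group. If $w_j$ is its prefix of length $j$, then $U_j$ is the conjugate by $w_j$ of the pro-unipotent radical of an Iwahori subgroup. Part (c) is the identity $\sum_{i<j}\beta_i=\hat\rho-w_{j-1}\hat\rho$, where $\hat\rho$ is the affine Weyl vector, evaluated on the coroot of $\beta_j$.

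\begin{lemma}\label{iwahori}
With the notation of Section 3.1, let $U_j'=U_{j-1}\cap U_j$.
\begin{enumerate}
\item[(a)] The group $U_j'$ is normalized by $e^{\fh}$ and by $\iota_j(SL_2(\C))$. Moreover $U_{j-1}=x_j(\C)\ltimes U_j'$ and $U_j=y_j(\C)\ltimes U_j'$.
\item[(b)] Every $g\in U_j$ factors uniquely in $U_j$ as $g_+g_-$, where $g_+$ is a power series with $g_+(0)=1$ and $g_-\in\exp\fn_+[z^{-1}]$. The factor $g_-$ has bounded degree and is a polynomial function of finitely many coefficients of $g$.
\item[(c)] $\displaystyle\sum_{i<j}(\alpha_i,\alpha_j^\vee)=\frac2{|\alpha_j|^2}\big(n_jh^\vee-(\rho,\alpha_j)\big)-1$.
\end{enumerate}
\end{lemma}

\end{document}
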